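\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Roman{mainThm}}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\cp}{\mathbb{C}_p}
\newcommand{\af}{\mathbb{A}_f}
\newcommand{\afp}{\mathbb{A}_f^p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\tGm}{\widetilde{\mathbb{G}}_m}
\newcommand{\sP}{\mathsf{P}}
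\newcommand{\sG}{\mathsf{G}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Sh}{\mathbf{Sh}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
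\DeclareMathOperator{\val}{val}

\title[Mixed and toroidal Igusa stacks]{Igusa stacks for mixed Shimura varieties and their toroidal compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Igusa stacks for all mixed Shimura varieties of abelian type, at every prime, and we extend the fiber product formula over the toroidal boundary. This gives compactifications that are proper over the stack of bundles on the Fargues--Fontaine curve. For an arbitrary mixed Shimura datum, we reduce the existence of the Igusa stack to the case of its pure quotient. These results extend the main geometric theorem of Daniels--van Hoften--Kim--Zhang.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Scholze's fiber product conjecture predicts that a Shimura variety with infinite level at $p$ descends along the Beauville--Laszlo map to a v-stack over $\Bun_G$, its Igusa stack. This was proved in PEL cases by Zhang \cite{Zha}, for Hodge type data by Daniels--van Hoften--Kim--Zhang \cite{DHKZ1} and Kim \cite{Kim}, in some further cases by Schnelle \cite{Schn}, and for all data of abelian type in \cite[Theorem I]{DHKZ2}.

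Less is known at infinity. Zhang constructed a minimal compactification of the Igusa stack for unramified PEL data of type $A$ or $C$ whose boundary has codimension at least two, and Caraiani--Hamann--Zhang \cite{CHZ} descended the Baily--Borel stratification to it. Toroidal compactifications have been described in PEL cases, one fiber of the Hodge--Tate period map at a time, starting with \cite{CS}. Their boundary charts are mixed Shimura varieties. Mao--Wu \cite{MW} constructed shtukas on these charts and log shtukas on the compactifications. To our knowledge, a fiber product formula was available neither for mixed Shimura varieties nor for toroidal compactifications beyond the case of curves. We prove both.

\subsection{Main geometric results}
Let $(\sP,\sX)$ be a mixed Shimura datum, with unipotent radical $\sW$ and pure quotient $\sG=\sP/\sW$. We say that it is of \emph{abelian type} if its pure quotient is. Let $E$ be the completion of the reflex field at a place above a prime $p$, and put $P=\sP_{\qp}$. For a neat compact open subgroup $K^p\subset\sP(\afp)$, consider the diamonds
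\[
\Sh_{K^p}(\sP)=\varprojlim_{K_p}\Sh_{K_pK^p}(\sP)\ \subset\ \Sh^{\tor}_{K^p}(\sP)=\varprojlim_{K_p,\Sigma}\Sh_{K_pK^p,\Sigma}(\sP)
\]
over $\Spd E$, where $\Sh_{K,\Sigma}(\sP)$ is the toroidal compactification attached to a cone decomposition $\Sigma$. The local objects for the non-reductive group $P$ are defined in Section \ref{sub:local}.

\begin{mainThm}\label{Thm:Main}
Let $(\sP,\sX)$ be of abelian type. There are v-stacks $\Igs_{K^p}(\sP)$ and $\Igs^{\tor}_{K^p}(\sP)$, the first open and dense in the second, and Cartesian squares
\[\begin{tikzcd}
\Sh_{K^p}(\sP)\arrow[hook]{r}\arrow{d}&\Sh^{\tor}_{K^p}(\sP)\arrow{r}{\pi_{\HT}}\arrow{d}&\Gr_{P,\mu^{-1}}\arrow{d}{\BL}\\
\Igs_{K^p}(\sP)\arrow[hook]{r}&\Igs^{\tor}_{K^p}(\sP)\arrow{r}{\overline\pi_{\HT}}&\Bun_{P,\mu^{-1}}
\end{tikzcd}\]
in which $\overline\pi_{\HT}$ is proper. For every $\ell\neq p$, the stack $\Igs_{K^p}(\sP)$ is $\ell$-cohomologically smooth, of dimension zero, and its dualizing sheaf is constant. The limits over $K^p$ satisfy Kim's Hecke and Frobenius axioms, are uniquely determined by them, and are functorial in $(\sP,\sX)$.
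\end{mainThm}

For $\sW=1$, the outer rectangle and the smoothness statement are \cite[Theorem I]{DHKZ2}, which we use as an input. The right square appears to be new already for Siegel varieties of genus at least two. Away from the boundary, we need no restriction on the type.

\begin{mainThm}\label{Thm:Reduction}
Let $(\sP,\sX)$ be any mixed Shimura datum whose pure quotient admits an Igusa stack at the chosen place. Then $(\sP,\sX)$ admits an Igusa stack: the outer rectangle and the smoothness statement of Theorem \ref{Thm:Main} hold. Among Igusa stacks lying over that of the pure quotient, it is unique and functorial.
\end{mainThm}

Both theorems rest on an invariance property of degenerating abelian varieties.

\begin{mainThm}[Theorem \ref{Thm:Raynaud}]\label{Thm:IntroRaynaud}
Suppose that two principally polarized abelian varieties with full level structure, over possibly different untilts of an algebraically closed field, define the same point of the Siegel Igusa stack. Then their Raynaud lattices are identified after inverting $p$, and their real-valued monodromy pairings agree up to an explicit power of $p$.
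\end{mainThm}

\begin{Rem}
The statement one ultimately wants is Theorem \ref{Thm:Main} for all mixed Shimura data. We do not prove this. Theorem \ref{Thm:Reduction} reduces its open part to pure data, while our argument at the boundary uses the abelian type hypothesis.
\end{Rem}

\begin{Rem}
The limit over $\Sigma$ cannot be dropped, since a fiber product formula makes $P(\qp)$ act on the compactification. For Siegel varieties of genus $g\ge2$, a fixed $\Sigma$ would give a polyhedral decomposition of the cone of positive definite forms that is stable under a finite index subgroup of $\mathrm{SL}_g(\Z[1/p])$. This is impossible, because such a subgroup is dense in $\mathrm{SL}_g(\R)$.
\end{Rem}

\begin{Rem}
For $\sP=\Q^{2g}\rtimes\GSp_{2g}$, Theorem \ref{Thm:Main} shows that the universal cover $\varprojlim_nA$ of the universal abelian variety descends to the whole Siegel Igusa stack, across all reduction types. Local constancy of this cover in moduli was discovered by Heuer \cite{Heu}.
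\end{Rem}

\subsection{The proof of Theorem \ref{Thm:Main}}
Following Kim \cite{Kim}, we encode an Igusa stack by its descent datum $\Theta$. We also borrow from him the strategy of comparing two such maps by a connectedness argument on local Shimura varieties.

\textbf{Step 1:} We prove Theorem \ref{Thm:IntroRaynaud}. Along a fiber of the map to the Igusa stack, the prime-to-$p$ Tate module is constant. This forces the monodromy pairing to take only countably many values, and so to be locally constant.

\textbf{Step 2:} A polarized $1$-motive $[\Z\to\cG]$ satisfying a positivity condition has a quotient $\cG/\Z$ that is an abelian variety. By Step 1, the Siegel descent datum preserves the locus of such quotients. A torus action then removes the positivity condition.

\textbf{Step 3:} We pass to general mixed data by fiber products and pushouts, along the lines of Pink's reduction lemma \cite[2.26]{Pink}.

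\textbf{Step 4:} We extend $\Theta$ over the boundary by a Riemann extension theorem, in the spirit of \cite[Section 2.3]{Sch15}. For Siegel varieties the necessary bounds come from Step 1. The general case follows by functoriality, and by realizing the universal abelian variety as a boundary divisor.

\subsection{Organization of the paper}
Section \ref{Sec:Prelim} contains the local geometry and a rigidity statement. Theorems \ref{Thm:IntroRaynaud}, \ref{Thm:Reduction} and \ref{Thm:Main} are proved in Sections \ref{Sec:Raynaud}, \ref{Sec:Mixed} and \ref{Sec:Toroidal}, respectively.

\subsection{Notation and conventions}
\begin{itemize}[leftmargin=*]
\item Signs are as in \cite{DHKZ2,Kim}. We identify varieties, adic spaces and locally profinite sets with their v-sheaves. Unadorned products are over $\Spd\mathbb{F}_p$, and $\phi$ is the absolute Frobenius.
\item A \emph{geometric point} is a map from $\Spa C=\Spa(C,\cO_C)$, with $C$ an algebraically closed perfectoid field of characteristic $p$. Two maps to a separated v-sheaf are equal if they agree on geometric points.
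\item We write $\val=-\log|\cdot|$. A valuation on $C$ induces one on each untilt $C^\sharp$.
\item For a commutative group $A$ we put $\widetilde A=\varprojlim_nA$, the limit along multiplication by all $n\geq 1$. The group $\tGm(R^\sharp)=\tGm(R)$ depends only on the tilt $R$.
\end{itemize}

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Mixed Shimura varieties}

\subsubsection{}\label{sss:mixed}
Mixed Shimura data are those of \cite[Definition 2.1]{Pink} for which $\sX\to\Hom(\mathbb{S}_{\mathbb{C}},\sP_{\mathbb{C}})$ is injective, so that the pure quotient is a Shimura datum in Deligne's sense. We usually omit $\sX$. Let $\sU\subset\sW$ be the weight $-2$ part, let $\sV=\sW/\sU$, and put $\Sh(\sP)=\varprojlim_K\Sh_K(\sP)$. We use the following facts from \cite[Chapters 2, 3 and 11]{Pink}.
\begin{enumerate}[label=(M\arabic*)]
\item There is a splitting $\sP=\sW\rtimes\sG$ of mixed data, and $\sP$ and $\sG$ have the same reflex field. The Hodge cocharacter $\mu$ has weights $0,1$ on $\sV$ and weight $1$ on $\sU$. The connected center of $\sG$ acts on $\sV\oplus\sU$ through an almost direct product of a split torus and a compact torus. Any $\sG$-equivariant bracket $\wedge^2\sV\to\sU$ defines a mixed datum.
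\item For neat $K$, the map $\Sh(\sP)\to\Sh_K(\sP)$ is a torsor under $K/(K\cap Z_\sP(\Q)^-)$. If $\sP_1\to\sP_0$ is the quotient by a unipotent normal subgroup, then $\Sh(\sP_1)\to\Sh(\sP_0)$ is a v-cover. Its base change along a morphism $\sP_2\to\sP_0$ is $\Sh(\sP_1\times_{\sP_0}\sP_2)\to\Sh(\sP_2)$.
\item There are an abelian scheme $A$ and a torus $\cT$ over some $\Sh_K(\sG)$ such that $\Sh(\sP/\sU)\to\Sh(\sG)$ is the pullback of $\widetilde A$, and $\Sh(\sP)\to\Sh(\sP/\sU)$ is a torsor under the pullback of $\widetilde\cT$. These structures are Hecke equivariant.
\end{enumerate}

\subsubsection{}\label{sss:polarize}
Decompose $\sV=\bigoplus\sV_i$ under the maximal split central torus of $\sG$. By (M1), the connected center acts on $\sV_i$ through a torus that is compact modulo scalars. By \cite[Proposition 2.3.2]{Del} there is thus a symplectic form $\psi_i$ such that $\sG\to\GSp(\sV_i,\psi_i)$ is a morphism of Shimura data. We obtain an embedding
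\begin{equation}\label{eq:Kuga}
\sP/\sU\hookrightarrow\sG\times\prod_i\bigl(\sV_i\rtimes\GSp(\sV_i)\bigr),
\end{equation}
which is injective on $\Sh(-)$ by (M2).

\subsection{Local preparations}\label{sub:local}

\subsubsection{}
Let $\Gr=\Gr_{P,\mu^{-1}}$ be the $L^+P$-orbit of $\xi^{-\mu}$ in the $\mathbf{B}^+_{\mathrm{dR}}$-affine Grassmannian of $P$ over $\Spd E$. Since $\mu$ has nonnegative weights on $\Lie W$, the normal subgroup $L^+W$ acts trivially on this orbit. Hence $\Gr\to\Gr_{G,\mu^{-1}}$ is an isomorphism. The only period map compatible with $\sP\to\sG$ is therefore
\[
\pi_\HT\colon\Sh(\sP)\to\Sh(\sG)\to\Gr_{G,\mu^{-1}}=\Gr .
\]
Let $\Bun_P$ be the stack of $P$-bundles on the Fargues--Fontaine curve, and let $\Bun_{P,\mu^{-1}}$ be the preimage of $\Bun_{G,\mu^{-1}}$. Modifying the trivial bundle gives $\BL\colon\Gr\to\Bun_{P,\mu^{-1}}$. We write $\cE_x=\BL(\pi_\HT(x))$.

For a perfectoid space $T$ and $\cE\in\Bun_{P,\mu^{-1}}(T)$, put
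\[
\cM_\cE=T\times_{\Bun_P}\Gr,\qquad\cZ_\cE=\cM_\cE/P(\qp).
\]
The group $P(\qp)\times\phi^\Z$ acts on $\cM_\cE$ through the second factor, because $\phi$ is canonically trivial on $\Bun_P$. A map out of $\cM_\cE$ is called \emph{equivariant} if it commutes with this group. Let $Q\subset P_{\overline E}$ be the connected subgroup whose Lie algebra is the sum of the nonpositive weight spaces of $\mu$. Then $d=\dim P/Q$ is the dimension of $\Sh_K(\sP)$. Finally, put $\cY_{C,E}=\cY_{(0,\infty)}(C)\times_{\qp}E$, an adic space with diamond $\Spa C\times\Spd E$.

\begin{Lem}\label{Lem:Local}
Let $\cE\in\Bun_{P,\mu^{-1}}(T)$.
\begin{enumerate}[(i)]
\item The map $\cM_\cE\to\cZ_\cE$ is a $P(\qp)$-torsor, and $\cZ_\cE$ is open in an \'etale locally trivial $P/Q$-bundle over $T\times\Spd E$.
\item If $f$ is the quotient of $\sP$ by a unipotent normal subgroup, then $\cZ_\cE\to\cZ_{f_*\cE}$ is a bundle of affine spaces.
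\item The geometric fibers of $\cZ_\cE\to T\times\Spd E$ are nonempty and connected. In particular, $\BL$ is a v-cover.
\item If $T=\Spa C$, then $\cZ_\cE$ is a smooth adic space over $\cY_{C,E}$. The only nonempty open and closed subset of $\cM_\cE$ that is stable under $P(\qp)\times\phi^\Z$ is $\cM_\cE$ itself.
\end{enumerate}
\end{Lem}

\begin{proof}
A point of $\cM_\cE$ consists of an untilt over $E$, a modification $\cE'$ of $\cE$ of type $\mu$, and a trivialization of $\cE'$. The weights of $\mu$ on $\Lie P$ are at most $1$, so the stabilizer of $\xi^\mu$ in $L^+P$ is the preimage of $Q$. The modifications of type $\mu$ thus form the twist of $P/Q$ by the fiber of $\cE$ at the untilt. For $T=\Spa C$, this twist is the smooth adic space $\cE\times^PP/Q$ over $\cY_{C,E}$.

The cohomology of $\cO$ on the relative curve sheafifies to $\qp$ in degree zero \cite[Proposition II.2.5]{FS}, and $W$ is an extension of vector groups. Hence the trivial $P$-bundle has automorphism group $P(\qp)$, and $\cE'$ is pro-\'etale locally trivial if and only if its pushout to $G$ is. The latter condition is open \cite[Theorem III.2.4]{FS}. This proves (i) and (ii).

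For reductive groups, the fibers in (iii) are $p$-adic period domains. They are nonempty and connected by \cite[Theorem 1.1]{GL}, and the general case follows from (ii). Part (iv) follows, since $\cZ_\cE\to\cY_{C,E}$ is open and $\cY_{C,E}/\phi^\Z$ is connected.
\end{proof}

\begin{Def}
A \emph{test space} over $C$ is a connected adic space that is smooth over $\cY_{C,E}$ or over an untilt $\Spa C^\sharp$. A v-sheaf over $\Spa C$ is \emph{stiff} if every map to it from a test space, over $\Spa C$, factors through $\Spa C$.
\end{Def}

\begin{Lem}\label{Lem:Stiff}
Perfectoid spaces over $C$ are stiff. The geometric fibers of $\Sh(\sP)\to\Sh(\sG)$ are stiff. If $\sP$ is of abelian type, so are the geometric fibers of $\pi_\HT$.
\end{Lem}

\begin{proof}
Let $Z$ be an affinoid test space. The ring $\cO(Z)$ is noetherian \cite{Ked}, and $Z$ has a $C$-point $z$ because classical points are dense in $\cY_{C,E}$. Let $f\in\cO^\flat(Z)$. The elements $((f-f(z))^{1/p^n})^\sharp$ generate a proper ideal of $\cO(Z)$ that equals its square. This ideal is generated by an idempotent, so it is zero. Thus $\cO^\flat(Z)=C$, and every map from a test space to a perfectoid space is locally constant, hence constant.

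Subsheaves of stiff sheaves are stiff, and so is any sheaf mapping to a stiff sheaf with stiff fibers. The remaining claims now follow from (M3). Indeed, $\widetilde{\mathbb{G}}_{m,C}$ is perfectoid, so is $\widetilde A$ for an abelian variety $A$ by \cite{BGH}, and so is $\Sh(\sG)_{C^\sharp}$ in the abelian type case by \cite{Sch15,Shen,HJ}.
\end{proof}

\subsection{Uniformization maps}

\begin{Def}[cf.\ {\cite[Definition 2.1.6]{DHKZ2}}]\label{Def:Theta}
Let $\pi\colon\cS\to\Gr$ be a $\sP(\af)$-equivariant map of v-sheaves. A \emph{global uniformization} of $\cS$ is a map $\Theta\colon\cS\times_{\Bun_P}\Gr\to\cS$ with the following properties.
\begin{enumerate}
\item It is equivariant for $\sP(\afp)$ on the first factor and for $P(\qp)\times\phi^\Z$ on the second, and it is invariant under $P(\qp)$ on the first factor.
\item We have $\pi\circ\Theta=\mathrm{pr}_2$, $\Theta(x,\pi(x))=x$ and $\Theta(\Theta(x,m),m')=\Theta(x,m')$.
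\end{enumerate}
\end{Def}

We suppress the isomorphisms of bundles from the notation. Since $\phi\times\phi$ is the absolute Frobenius, the condition on $\phi$ is equivalent to invariance under $\phi\times\mathrm{id}$. Condition (2) says that $\Theta$ is a descent datum along the v-cover $\BL$. So $\Theta$ is the same as an Igusa stack for $\cS$ satisfying Kim's axioms. We use the following results on pure data.

\begin{Thm}\label{Thm:Pure}
\leavevmode
\begin{enumerate}[(i)]
\item If $\sG$ is of abelian type, then $\Sh(\sG)$ has a global uniformization $\Theta_\sG$ \cite[Theorem I]{DHKZ2}.
\item Global uniformizations of pure Shimura varieties are unique and functorial, and their existence passes to subdata \cite[Theorems A, B, C]{Kim}.
\item If $f$ is an ad-isomorphism of pure data with the same local reflex field, then $\cZ_\cE\to\cZ_{f_*\cE}$ is an isomorphism \cite[Lemma 4.3.3]{DHKZ2}.
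\end{enumerate}
\end{Thm}

\begin{Prop}\label{Prop:Rigidity}
Let $\sP,\sP'$ be mixed data and let $P\to P'$ be a homomorphism carrying $\mu$ to $\mu'$. Let $\cS'\to\Gr'$ have stiff geometric fibers and a global uniformization $\Theta'$. Let $m_0$ be a geometric point of $\Gr$ and put $\cE=\BL(m_0)$. Then every equivariant map $\theta\colon\cM_\cE\to\cS'$ over $\Gr'$ satisfies $\theta(m)=\Theta'(\theta(m_0),m)$.
\end{Prop}

\begin{proof}
Consider the map $\gamma(m)=\Theta'(\theta(m),m_0)$ from $\cM_\cE$ to the fiber of $\cS'$ at $m_0$. It is $P(\qp)$-invariant, so it factors through $\cZ_\cE$ and is locally constant. By Definition \ref{Def:Theta}(2), the open and closed locus $\{\gamma=\theta(m_0)\}$ is exactly where the asserted formula holds. That locus contains $m_0$ and is stable under $P(\qp)\times\phi^\Z$. Now apply Lemma \ref{Lem:Local}(iv).
\end{proof}

\subsubsection{}
We call a morphism $f\colon\sP_1\to\sP$ of mixed data \emph{connected} if it preserves the local reflex field, and every $\cZ_\cE\to\cZ_{f_*\cE}$ is a v-cover whose geometric fibers are connected smooth rigid spaces. By Lemma \ref{Lem:Local}(ii), quotients by unipotent normal subgroups are connected.

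\begin{Lem}\label{Lem:Pushout}
Let $f\colon\sP_1\to\sP$ be connected, and let $\theta\colon\cM_\cE\to\Sh(\sP)$ be equivariant, where $\cE$ is a $P_1$-bundle. If the composite of $\theta$ with $\Sh(\sP)\to\Sh(\sG)$ factors through an equivariant map on $\cM_{f_*\cE}$, then so does $\theta$.
\end{Lem}

\begin{proof}
Extend $\theta$ by equivariance to $P(\qp)\times^{P_1(\qp)}\cM_\cE=\cZ_\cE\times_{\cZ_{f_*\cE}}\cM_{f_*\cE}$, a v-cover of $\cM_{f_*\cE}$. Each geometric fiber of this cover is a test space that maps into a fiber of $\Sh(\sP)\to\Sh(\sG)$. By Lemma \ref{Lem:Stiff} the map is constant on it, and so the map descends.
\end{proof}

\section{Raynaud data on the Siegel Igusa stack}\label{Sec:Raynaud}

This section proves Theorem \ref{Thm:IntroRaynaud}. Let $L$ be a self-dual symplectic lattice of rank $2g$ and let $\sG=\GSp(L_\Q)$. A point of $\Sh(\sG)$ is a principally polarized abelian variety $A$ with a symplectic similitude $L\otimes\widehat\Z\cong\mathrm{T}A$.

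\subsection{The invariants}

\subsubsection{}
At a geometric point $x$, Raynaud uniformization \cite{BL} writes $A=\cG_x/M_x$. Here $\cG_x$ is an extension of an abelian variety with good reduction by a torus, and $M_x$ is a lattice. The valuations of the periods define a positive definite pairing $b_x\colon M_x\times M_x\to\R$. Put
\[
\Lambda_x=\Hom(M_x,\Z)=H^1(|A|,\Z),
\]
where $|A|$ is the Berkovich space. Then $\Lambda_x\otimes\widehat\Z$ is the direct summand of $\Hom(\mathrm{T}A,\widehat\Z)$ that annihilates $\mathrm{T}\cG_x$. The Hodge--Tate filtration of $A$ is that of the $p$-divisible group of $\cG_x$, by \cite[Proposition 3.3.1]{Sch15}. Hence each $\lambda\in\Lambda_x$ extends from $\mathrm{T}_pA\otimes\cO$ to a map of vector bundles $\cE_x\to\cO$. We regard $\Lambda_x$ as a subgroup
\begin{equation}\label{eq:realization}
\Lambda_x\subset\Hom(L,\afp)\times\Hom(\cE_x,\cO).
\end{equation}

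\subsubsection{}\label{sss:c}
The similitude factor of the level structure is a generator of $\widehat\Z(1)$. Its prime-to-$p$ part $\zeta_x^p$ is a system of roots of unity in the tilt. Its $p$-part $\epsilon$ gives, through multiplication by $\log[\epsilon]$, an isomorphism $\zeta_{x,p}$ from the similitude line bundle of $\cE_x$ to $\cO(1)$. For $x'=\Theta_\sG(x,m)$ we have $\cE_{x'}=\cE_x$, so we can form
\[
c(x,m)=\zeta_{x'}/\zeta_x\in\af^\times .
\]
This is a continuous cocycle on $\Sh(\sG)\times_{\Bun_G}\Gr$.

We record its behavior in $m$. An element of $G(\qp)$ changes the abelian variety $A'$ at $x'$ by a $p$-power quasi-isogeny that scales the polarization by some $p^k$. It preserves $\Lambda_{x'}[1/p]$ in \eqref{eq:realization}, and it multiplies both $b_{x'}$ and $c$ by $p^k$. The Frobenius $\phi$ keeps $A'$ and twists the identification of the tilt of its base with $C$. It preserves $\Lambda_{x'}$. It raises elements of the tilt to the power $p^{\pm1}$, so it multiplies both $b_{x'}$ and $c$ by this same factor.

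\subsubsection{}\label{sss:FC}
For $n\ge3$ prime to $p$, let $\cA_n\subset\overline\cA_n$ be the Siegel scheme of level $n$ over $\Z_p$ and its toroidal compactification. We use one $\GL_g(\Z)$-admissible decomposition for all $n$, chosen smooth, projective and without self-intersections. A geometric point $x$ extends to an $\cO_{C^\sharp}$-point of $\overline\cA_n$. Let $t_i(x)$ be the valuation, at this point, of a local equation of the $i$-th boundary component.

By \cite[Theorems IV.5.7 and IV.6.7]{FC}, the nonzero $t_i(x)$ are the coordinates of $b_x/n$ in the cone containing it. More precisely, the valuations of the boundary equations define a continuous map to the cone complex of $\overline\cA_n$, and this map records the isomorphism class of the triple
\begin{equation}\label{eq:triple}
\bigl(\Lambda_x,\ b_x,\ \Lambda_x/n\hookrightarrow\Hom(L,\Z/n)\bigr).
\end{equation}

Say that $(M',b')$ is \emph{$k$-close} to $(M,b)$ if $p^kM\subset M'\subset p^{-k}M$ and $b'=p^jb$ with $|j|\le k$. By reduction theory, a rational polyhedral cone is covered by finitely many cones of our decomposition. Hence for each $k$ there is a finite set $\mathfrak{A}_k$ of rational matrices with the following property: if $(M_{x'},b_{x'})$ is $k$-close to $(M_x,b_x)$, then
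\begin{equation}\label{eq:matrices}
t(x')=a\cdot t(x)\quad\text{for some }a\in\mathfrak{A}_k .
\end{equation}

\subsection{Invariance}
Put $\cR=\Gr\times_{\Bun_G}\Gr$.

\begin{Thm}\label{Thm:Raynaud}
The function $c$ is locally constant with values in $p^\Z\subset\af^\times$. For every geometric point $(x,m)$, with $x'=\Theta_\sG(x,m)$, we have
\[
\Lambda_{x'}[1/p]=\Lambda_x[1/p]\ \text{ in \eqref{eq:realization}},\qquad b_{x'}=c(x,m)\,b_x .
\]
Over a quasi-compact subset of $\cR$, the pair $(M_{x'},b_{x'})$ is $k$-close to $(M_x,b_x)$ for a uniform $k$.
\end{Thm}

\begin{proof}
Fix $x$. We may take $C^\sharp$ to be the completed algebraic closure of its residue field, so that $\Gamma=\val(C^\times)$ is countable and divisible. We normalize all valuations to extend that of $C$. Let $Z$ be a connected component of $\cM_{\cE_x}/G(\Z_p)$. It is a test space, and $\Theta_\sG(x,-)$ maps it compatibly to all the $\cA_n$.

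\emph{Step 1: the $t_i$ take values in $\Gamma$ on $Z$.} Suppose that $r=t_i(z)\notin\Gamma$. Near $z$ we have $t_i=\val(q)$ for a unit $q$. Adjoin $p$-power roots of $p$ and of toric coordinates. This gives a perfectoid cover of a neighborhood of $z$, whose tilt is the perfection of an affinoid rigid space $Z'$ over $C$. By the approximation lemma \cite[Corollary 6.7]{Sch12}, we have $\val(q)=p^{-k}\val(u)$ for some $k$ and some unit $u$ on $Z'$.

There is a unique point $\eta$ of $\mathbb{G}_{m,C}$ at which the coordinate has valuation $p^kr$, and its value group is $\Gamma\oplus\Z p^kr$. The fiber of $u$ over $\eta$ is a nonempty affinoid, so it has a point that is finite over $\eta$. We obtain a perfectoid field $F$ and an $F$-point of $Z$ with $t_i=r$ and
\[
\val(F^\times)\subset\Gamma\oplus N^{-1}\Z[1/p]\,r
\]
for some $N$. This point lifts to $\cA_{n\ell^j}$ for every $j$, where $\ell\ne p$ is a prime. By \ref{sss:FC} we get $r/\ell^j\in\val(F^\times)$ for every $j$, a contradiction.

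\emph{Step 2: constancy away from $p$.} The map from $Z$ to the cone complex of $\overline\cA_n$ is continuous and has countable image, so it is constant. For geometric points $z,z'$ of $Z$, the isomorphisms between the triples \eqref{eq:triple} therefore form a nonempty finite set. These sets decrease as $n$ becomes more divisible, so they have a common element. Thus $\Lambda_z$ and $\Lambda_{z'}$ have the same image in $\Hom(L,\afp)$, and $b_z=b_{z'}$ under this identification.

\emph{Step 3: constancy at $p$.} The space $|A_z|$ is the limit of the compact spaces attached to the models of $A_z$ over finite extensions of its residue field in $\cA_n^{\mathrm{an}}$. By topological proper base change, a class $\lambda\in H^1(|A_z|,\Z)$ spreads out over an \'etale neighborhood in the sense of Berkovich. Pull this neighborhood back to $Z$. The realization of $\lambda$ becomes a section of $\Hom(L,\afp)\times\Hom(\cE_x,\cO)$. This sheaf is a locally profinite set, since $\cE_x$ has nonnegative slopes, so the section is locally constant. Hence $\Lambda_z\subset\Lambda_{z'}$ in \eqref{eq:realization} for all $z'$ near $z$. Equality holds by Step 2.

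\emph{Step 4: conclusion.} The function $c$ is also constant on $Z$, being continuous with totally disconnected target. Consider the triple $(\Lambda_{x'}[1/p],b_{x'},c)$, up to scaling the last two entries by a common power of $p$. It is a locally constant function on $\cM_{\cE_x}$, and it is invariant under $G(\qp)\times\phi^\Z$ by \ref{sss:c}. By Lemma \ref{Lem:Local}(iv) it equals its value $(\Lambda_x[1/p],b_x,1)$ at the base point. As $p^\Z$ is discrete in $\af^\times$, the function $c$ is locally constant.

\emph{Step 5: uniformity.} The absolute value $|c|_p$ is a locally constant function on $\cR$, so $c$ is bounded over quasi-compact subsets. A point of $\cR$ is a bundle $\cE$ with two trivializations, away from divisors $D_1$ and $D_2$ respectively. Through these, a pair $\lambda_1,\lambda_2\in\Hom(L,\qp)$ gives two maps $\cE\to\cO(D_1+D_2)$. The locus in $\cR\times\Hom(L,\qp)^2$ where they agree is closed \cite[Proposition II.2.16]{FS}, and on it $\lambda_1=0$ if and only if $\lambda_2=0$. Restricting to the compact set $\max\|\lambda_i\|=1$, we see that $\|\lambda_1\|/\|\lambda_2\|$ is bounded above and below over a quasi-compact subset of $\cR$. Finally, $\Lambda_x$ and $\Lambda_{x'}$ are cut out in $\Lambda_x[1/p]$ by $\|\lambda_1\|\le1$ and $\|\lambda_2\|\le1$.
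\end{proof}

\section{Igusa stacks for mixed Shimura varieties}\label{Sec:Mixed}

We now prove Theorem \ref{Thm:Reduction}. Moduli spaces of $1$-motives are treated in Section \ref{sub:motives}. They yield a general uniqueness statement in Section \ref{sub:unique}, which lets us finish the construction in Section \ref{sub:finish}.

\subsection{Igusa stacks for $1$-motives}\label{sub:motives}

\subsubsection{}
Keep $\sG=\GSp(L_\Q)$, with $g\ge1$. Let $L'=\Z e\oplus L\oplus\Z f$ be the sum of $L$ and a hyperbolic plane, and put $\sG'=\GSp(L'_\Q)$. Let $\lambda_0\colon L'\to\Z$ be the coefficient of $f$, and let $\sH_g\subset\sG'$ be its stabilizer. This is the semidirect product of a Heisenberg group with $\sG$. It is a mixed datum with $\sH_g/\sU=L_\Q\rtimes\sG$. In this subsection $\sP=\sH_g$.

By \cite{Bry} and \cite[Chapter 10]{Pink}, the space $\Sh(\sH_g)$ classifies principally polarized $1$-motives
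\[
[\Z\to\cG],\quad1\mapsto u,\qquad0\to\Gm\to\cG\to B\to0,
\]
together with a symplectic similitude from $L'\otimes\widehat\Z$ to the Tate module that carries $\lambda_0$ to the projection onto $\widehat\Z$. The group $\tGm$ acts by multiplying $u$ and its chosen division points, with quotient $\Sh(\sH_g/\sU)$. A Hecke operator that scales the polarization by $a\in\Q_{>0}$ intertwines $t\in\tGm$ with $t^a$.

The canonical metric on the Poincar\'e bundle gives a continuous homomorphism $\cG\to\R$ extending $\val$ on $\Gm$. Let $h(x)$ be its value on $u$, so that $h(tx)=h(x)+\val(t)$. The locus $\cN=\{h>0\}$ is open and Hecke stable, and $\tGm\times\cN\to\Sh(\sH_g)$ is a v-cover.

\begin{Lem}\label{Lem:j}
The assignment $x\mapsto\cG/u^\Z$ defines an $\sH_g(\af)$-equivariant map $j\colon\cN\to\Sh(\sG')$ compatible with $\pi_\HT$. On geometric points, $j$ is a bijection onto $\{y:\lambda_0\in\Lambda_y\}$. If $y=j(x)$, then the Raynaud lattice of $B$ is $\ker\lambda_0\subset M_y$ with the restricted pairing, and $h(x)=b_y^\vee(\lambda_0,\lambda_0)^{-1}$, where $b_y^\vee$ is the dual pairing.
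\end{Lem}

\begin{proof}
Consider first a geometric point, and let $B=\cG_B/M_B$ be the Raynaud uniformization. Then $\cG'=\cG\times_B\cG_B$ is a Raynaud extension with $\cG=\cG'/M_B$. Together with a lift of $u$, the lattice $M_B$ defines a principally polarized $1$-motive $[M_B\oplus\Z\to\cG']$. Its valuation pairing restricts to that of $B$ on $M_B$, and $h(x)$ is the Schur complement of this block. The pairing is thus positive definite exactly when $h(x)>0$. In that case $\cG/u^\Z$ is a principally polarized abelian variety with the stated invariants \cite{BL}. Its Tate module, with the Weil pairing, is that of $[\Z\to\cG]$.

Conversely, if $\lambda_0\in\Lambda_y$, put $\cG=\cG_y/\ker\lambda_0$. The polarization turns $\lambda_0$ into a subtorus $\Gm\subset\cG$, and $u$ is the image of $\lambda_0^{-1}(1)$. This construction is inverse to the previous one. By \cite[Proposition 3.3.1]{Sch15}, the Hodge--Tate filtration of $\cG/u^\Z$ is the preimage in $\mathrm{T}_p\cG\otimes C^\sharp$ of that of $B$. This is the compatibility with $\pi_\HT$.

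It remains to work in families, over an affinoid in the image of $\cN$ at finite level. There $h$ is bounded away from $0$ and $\infty$. Since the preimage in $\cG$ of a compact interval is compact, $u^\Z$ acts properly discontinuously, with smooth and proper quotient. As in \cite{BL}, the symmetric trivialization of the biextension descends the pullback of $(\mathrm{id},\mathrm{pol})^*\mathcal{P}_B$ to this quotient, where $\mathcal{P}_B$ is the Poincar\'e bundle. On each fiber the resulting line bundle induces twice the principal polarization above. It is therefore relatively ample, and the quotient is algebraic by relative GAGA \cite{Con}. The construction is functorial for isogenies, which gives the equivariance.
\end{proof}

\begin{Prop}\label{Prop:Heisenberg}
Both $\Sh(\sH_g)$ and $\Sh(\sH_g/\sU)$ have global uniformizations lifting $\Theta_\sG$. For $x\in\cN$ and $t\in\tGm$, the first one satisfies
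\begin{equation}\label{eq:Heisenberg}
j(\Theta(x,m))=\Theta_{\sG'}(j(x),m),\qquad\Theta(tx,m)=t^{c(x,m)}\,\Theta(x,m),
\end{equation}
where $c$ is pulled back from $\Sh(\sG)\times_{\Bun_G}\Gr$.
\end{Prop}

\begin{proof}
Let $(x,m)$ be a geometric point of $\cN\times_{\Bun_P}\Gr$ and put $y'=\Theta_{\sG'}(j(x),m)$. The isomorphism $\cE_{j(x)}\cong\cE_{y'}$ comes from $P$-bundles, so it respects $\lambda_0$. Theorem \ref{Thm:Raynaud} gives $\lambda_0\in\Lambda_{y'}[1/p]$, and then $\lambda_0\in\Lambda_{y'}$ because $\lambda_0$ is integral on the Tate module. Hence $y'=j(x')$ for a unique $x'\in\cN$.

Now let $(x,m)$ range over a quasi-compact open subset. There the valuations of $p$ in the two untilts have bounded ratio, and $(M_{y'},b_{y'})$ is $k$-close to $(M_{j(x)},b_{j(x)})$ for a fixed $k$, compatibly with $\lambda_0$. By Lemma \ref{Lem:j}, $h(x')$ stays in a compact subset of $\R_{>0}$. By \eqref{eq:matrices}, applied to the lattices $\ker\lambda_0$, the abelian part of $x'$ stays in a compact subset of $\cA_n^{\mathrm{an}}$. So $x'$ stays in a closed subsheaf $\cN_0\subset\cN$ that is proper over $\Spd\qp$. The map $j|_{\cN_0}$ is proper and injective, hence a closed immersion. Therefore $(x,m)\mapsto x'$ is a map of v-sheaves $\Theta_\cN$. It inherits the axioms from $\Theta_{\sG'}$ because $j$ is injective, and it lifts $\Theta_\sG$ by Proposition \ref{Prop:Rigidity}.

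Fix a geometric point $(t,x)$ of $\tGm\times\cN$. The map $m\mapsto t^{c(x,m)}\Theta_\cN(x,m)$ is equivariant by the transformation rules in \ref{sss:c}. If $\val(t)\ge0$ it takes values in $\cN$, so it equals $\Theta_\cN(tx,-)$ by Proposition \ref{Prop:Rigidity}. Any two geometric points of $\cN$ in one $\tGm$-orbit differ by such a $t$, in one order or the other. Thus the second formula in \eqref{eq:Heisenberg} descends along $\tGm\times\cN\to\Sh(\sH_g)$ and defines $\Theta$. The axioms hold because $c$ is a cocycle invariant under $\sG(\afp)$.

The composite of $\Theta$ with the projection to $\Sh(\sH_g/\sU)$ is $\tGm$-invariant, so it factors through $\Sh(\sH_g/\sU)\times_{\Bun_P}\Gr$. By Lemma \ref{Lem:Pushout} it factors further through $\Sh(\sH_g/\sU)\times_{\Bun_{P/U}}\Gr$. The axioms descend along these v-covers.
\end{proof}

\subsection{Uniqueness}\label{sub:unique}
Let $\sP$ again be an arbitrary mixed datum.

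\begin{Prop}\label{Prop:Unique}
Let $\sP_1\to\sP$ be a morphism, let $m_0$ be a geometric point of $\Gr_{P_1,\mu_1^{-1}}$, and put $\cE=\BL(m_0)$. Let $\theta_1,\theta_2\colon\cM_\cE\to\Sh(\sP)$ be equivariant maps over $\Gr$. If they agree at $m_0$ and have the same projection to $\Sh(\sG)$, then they are equal.
\end{Prop}

\begin{proof}
By Propositions \ref{Prop:Rigidity} and \ref{Prop:Heisenberg}, the two maps agree in each $\Sh(\sV_i\rtimes\GSp(\sV_i))$. By \eqref{eq:Kuga} they agree in $\Sh(\sP/\sU)$. By (M3), their ratio is a section of $\widetilde\cT$ over $\cM_\cE/K_p$ for a small $K_p\subset P_1(\qp)$. On a finite \'etale cover splitting $\cT$, the ratio is a map from a disjoint union of test spaces to a power of $\widetilde{\mathbb{G}}_{m,C}$, so it is locally constant. Hence $\{\theta_1=\theta_2\}$ is open and closed, and Lemma \ref{Lem:Local}(iv) applies.
\end{proof}

\subsubsection{}
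Suppose that $\Theta_\sG$ exists. We call $\sP$ \emph{good} if $\Sh(\sP)$ has a global uniformization lifting $\Theta_\sG$. A \emph{uniformization at} $x\colon T\to\Sh(\sP)$ is an equivariant map $\cM_{\cE_x}\to\Sh(\sP)$ that lifts $\Theta_\sG(x,-)$ and sends the tautological section to $x$.

\begin{Cor}\label{Cor:Permanence}
Assume that the pure quotients of all data below have Igusa stacks.
\begin{enumerate}[(i)]
\item Global uniformizations lifting those of the pure quotients are unique and functorial.
\item If there is a uniformization at some v-cover $T\to\Sh(\sP)$, then $\sP$ is good.
\item In the situation of \textup{(M2)}, if $\sP_0,\sP_1,\sP_2$ are good, then so is $\sP_1\times_{\sP_0}\sP_2$.
\item If $\sP_1$ is good, $\sP_1\to\sP$ is connected, and $\sP(\af)\times\Sh(\sP_1)\to\Sh(\sP)$ is a v-cover, then $\sP$ is good.
\end{enumerate}
\end{Cor}

\begin{proof}
Part (i) follows from Proposition \ref{Prop:Unique} and Theorem \ref{Thm:Pure}(ii). For (ii), the proposition shows that there is at most one uniformization at a geometric point. The given map therefore descends to $\Sh(\sP)\times_{\Bun_P}\Gr$. Each remaining axiom compares two uniformizations at the same geometric point, so it holds. Part (iii) follows from (i) and (M2). In (iv), Lemma \ref{Lem:Pushout} and Theorem \ref{Thm:Pure}(ii) give a uniformization at $\Sh(\sP_1)\to\Sh(\sP)$. Translate it by $\sP(\af)$ and apply (ii).
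\end{proof}

\subsection{Finishing the construction}\label{sub:finish}

\begin{Thm}\label{Thm:Good}
If $\Theta_\sG$ exists, then $\sP$ is good.
\end{Thm}

\begin{proof}
We may assume that $\sW\neq1$. Let $\sG_1\subset\sG$ be the smallest $\Q$-subgroup through which all the Hodge structures factor. It contains $\sG^{\mathrm{der}}$ and underlies a subdatum with the same reflex field. This subdatum has an Igusa stack by Theorem \ref{Thm:Pure}(ii). The morphism $\sW\rtimes\sG_1\to\sP$ is connected, by Theorem \ref{Thm:Pure}(iii) and the description in Lemma \ref{Lem:Local}. The map $\sG(\af)\times\Sh(\sG_1)\to\Sh(\sG)$ is a v-cover, as in the proof of \cite[Proposition 4.2.6]{DHKZ2}. By (M2) and Corollary \ref{Cor:Permanence}(iv), we may thus assume that $\sG=\sG_1$.

A character of $\sG$ is now determined by its composites with the Hodge structures. So $\sG$ acts on $\sU$ through a single rational character $\nu$, which is also the similitude character of every $\psi_i$ in \ref{sss:polarize}. After adjusting signs, $\psi=\sum\psi_i$ polarizes $\sV$ at a chosen point.

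Suppose that $\sV\ne0$, and let $\Psi\colon\wedge^2\sV\to\sU$ be the bracket. The bracket $\Psi'=(\Psi,\psi)$, with values in $\sU'=\sU\oplus\Q(\nu)$, defines a mixed datum $\sP'$ with $\sP'/\Q(\nu)=\sP$. The linear forms $l$ on $\sU'$ for which $l\circ\Psi'$ is a polarization form a nonempty open cone, so they include a basis. This basis exhibits $\sP'$ as a fiber product over $\sV\rtimes\sG$ of base changes of $\sH_g$ along the morphisms $\sG\to\GSp(\sV,l\circ\Psi')$. Likewise, $\sV\rtimes\sG$ is a base change of $\sH_g/\sU$. By Proposition \ref{Prop:Heisenberg} and Corollary \ref{Cor:Permanence}(iii), $\sP'$ is good. By Corollary \ref{Cor:Permanence}(iv), so is $\sP$.

Suppose that $\sV=0$. Then $\sP$ is a fiber product over $\sG$ of base changes of $\Ga\rtimes\Gm$ along $\nu$, so it suffices to treat $\Ga\rtimes\Gm$. The datum $\Ga\rtimes\GL_2$ is good, being the quotient of $\sH_1\times_{\sH_1/\sU}\sH_1$ by the diagonal Heisenberg group. The determinant $\Ga\rtimes\GL_2\to\Ga\rtimes\Gm$ is connected by Lemma \ref{Lem:Local}(iii) for $\GL_2$, and it induces a v-cover of Shimura varieties. We conclude by Corollary \ref{Cor:Permanence}(iv).
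\end{proof}

\subsection{Finite level and the dualizing sheaf}\label{sub:finite}
The sheaf $\Sh_{K^p}(\sP)$ is the sheaf quotient of $\Sh(\sP)$ by $K^p$, whether or not the action is free. Since $\Theta$ is $K^p$-equivariant, it induces a descent datum on this quotient. Descent along $\BL$ gives $\Igs_{K^p}(\sP)$ and its Cartesian square. The next result completes the proof of Theorem \ref{Thm:Reduction}.

\begin{Prop}
For $\ell\neq p$, the stack $\Igs_{K^p}(\sP)$ is $\ell$-cohomologically smooth over $\Spd\mathbb{F}_p$. Its dualizing sheaf $\omega$ is constant and sits in degree zero.
\end{Prop}

\begin{proof}
We adapt \cite[Lemma 5.1.7 and Proposition 5.1.9]{DHKZ2}. Put
\[
\cS=[\Sh_{K^p}(\sP)/(P(\qp)\times\phi^\Z)],\qquad\mathrm{Div}^1_E=\Spd E/\phi^\Z .
\]
By (M2), $\cS$ is a gerbe over a stack that has an \'etale cover by $\Sh_K(\sP)/\phi^\Z$. The gerbe is banded by a closed central subgroup of $P(\qp)$. Although $P(\qp)$ need not be unimodular, centrality makes the gerbe unimodular by \cite[Example 5.1.4(4)]{DHKZ2}. As in the proof of \cite[Lemma 5.1.7]{DHKZ2}, it is then cohomologically smooth with constant dualizing sheaf. Hence $\cS\to\mathrm{Div}^1_E$ is cohomologically smooth, and its dualizing sheaf is the constant sheaf twisted by $(d)[2d]$.

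By Lemma \ref{Lem:Local}, the map $\cS\to\Igs_{K^p}(\sP)\times\mathrm{Div}^1_E$ is surjective and cohomologically smooth, with the same dualizing sheaf. As $\mathrm{Div}^1_E$ is cohomologically smooth, so is $\Igs_{K^p}(\sP)$, and the pullback of $\omega$ to $\cS$ is constant in degree zero. The smooth cover $\cS\to\Igs_{K^p}(\sP)$ has connected geometric fibers by Lemma \ref{Lem:Local}(iv), so a trivialization of this pullback descends.
\end{proof}

\section{Toroidal compactifications}\label{Sec:Toroidal}

All data in this section are of abelian type. We show that $\Theta$ extends over the boundary.

\subsection{Setup}

\subsubsection{}
We use the projective toroidal compactifications $\Sh_{K,\Sigma}(\sP)$ of \cite[Chapters 6, 9 and 12]{Pink}. We call $\Sigma$ \emph{smooth} if the compactification is smooth with strict normal crossings boundary. Every finite subdivision of $\Sigma$ is refined by a smooth one. Hecke operators and morphisms of data extend after refining the decomposition on the source. So $\Sh^\tor(\sP)=\varprojlim_{K,\Sigma}\Sh_{K,\Sigma}(\sP)$ is functorial, is proper over $\Spd E$, and has a $\sP(\af)$-action. It contains $\Sh(\sP)$ as a dense open subspace, and its sheaf quotient by $K^p$ is $\Sh^\tor_{K^p}(\sP)$.

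The map $\pi_\HT$ extends to the minimal compactification of $\Sh(\sG)$, see \cite{Sch15} and \cite[Section 4.4]{BP}. Hence it extends to $\Sh^\tor(\sP)$. Put
\[
Y=\Sh^\tor(\sP)\times_{\Bun_P}\Gr .
\]
For a space $Y'$ over $Y$, its \emph{interior} $Y'^\circ$ is the preimage of $\Sh(\sP)$. We say that $\sP$ is \emph{extendable} if $\Theta_K\colon Y^\circ\to\Sh_K(\sP)$ extends to a map $Y\to\Sh_{K,\Sigma}(\sP)$ for all $K$ and $\Sigma$.

\subsubsection{}\label{sss:density}
The projection $Y\to\Sh^\tor(\sP)$ is open by Lemma \ref{Lem:Local}, so $Y^\circ$ is dense. Let $Y_1\to Y$ be a universally open v-cover, for example an \'etale cover or a sheaf quotient by a locally profinite group. Then the interior is dense in $Y_1$ and in $Y_1\times_YY_1$. Consequently, a map from $Y^\circ$ to a separated v-sheaf has at most one extension to $Y$, and it has one if it extends over $Y_1$. The same holds for open subspaces of $Y$.

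In particular, we may and do base change both factors of $Y$ to $\cp$. Functions on $Y$ take values in the untilt given by the second factor, and $\val$ is normalized using the first. A map on the interior of a quasi-compact open subspace of $Y$ has \emph{finite level} if it is invariant under an open subgroup of $\sP(\af)\times P(\qp)$. For example, $\Theta_K$ has finite level.

\subsection{A Riemann extension theorem}
Let $Y_\Sigma=\bigl(\varprojlim_{K_p'}\Sh_{K_p'K^p,\Sigma}(\sP)\bigr)\times_{\Bun_P}\Gr$, and let $\mathbb{D}$ be the perfectoid closed unit disc.

\begin{Lem}\label{Lem:Charts}
There are arbitrarily small $K$ with the following property. Let $\Sigma$ be smooth, and let $y\in Y_\Sigma$ lie over exactly $r$ boundary components, with local equations $q_1,\dots,q_r$. Let $Y'$ be a $K_p\times K_p$-stable open neighborhood of $y$. Then there is a diagram
\[
T\times\mathbb{D}^r\longleftarrow Y_1\longrightarrow Y',
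\]
where $T$ is affinoid perfectoid over the second copy of $\cp$, the left map is a profinite torsor, and the right map is universally open with $y$ in its image. In the coordinates $z_i$ of $\mathbb{D}^r$, the interior is $\{z_1\cdots z_r\ne0\}$ and each $\val(z_i)-\val(q_i)$ is bounded. Every $K_p\times K_p$-invariant function on $Y'^\circ$ descends to the interior of $T\times\mathbb{D}^r$.
\end{Lem}

\begin{proof}
By (M2), the kernel $N$ of the action of $K_p$ on $\Sh_{K^p}(\sP)$ is central, and $K_p/N$ acts freely. The center of $P$ meets $P^{\mathrm{der}}$ in a finite group, so $\Lie N$ has a complementary ideal. After shrinking $K_p$, we may assume that it is pro-$p$ and equal to $H\times N$. Then $\Sh_{K^p}(\sP)\to\Sh_K(\sP)$ is an $H$-torsor.

Choose an affinoid neighborhood $\Omega\subset\Sh_{K,\Sigma}(\sP)$ of the image of $y$, with boundary $\{q_1\cdots q_r=0\}$. Choose it \'etale over the product of a polydisc with coordinates $q_i$ and a torus. Let $\Omega_\infty$ be obtained by adjoining $p$-power roots of all coordinates. By Abhyankar's lemma, the normalized pullback of the level tower is an $H$-torsor $\widetilde\Omega\to\Omega_\infty$. The sheaf quotient of $\widetilde\Omega$ by $\Z_p(1)^d$ is the part of $\varprojlim_{K_p'}\Sh_{K_p'K^p,\Sigma}(\sP)$ over $\Omega$.

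By Lemma \ref{Lem:Local}(i), the space $(\widetilde\Omega\times_{\Bun_P}\Gr)/(H\times K_p)$ is \'etale over a $P/Q$-bundle on $\Omega_\infty\times\Spd\cp$. Restrict to $Y'$, localize in the \'etale topology, and adjoin $p$-power roots of toric coordinates on $P/Q$. We obtain a space that is qcqs and \'etale over $T_0\times\mathbb{D}^r$, with $T_0$ affinoid perfectoid and coordinates $q_i^\flat$ on $\mathbb{D}^r$. The space $T_0\times\{0\}$ is the limit of the products of $T_0$ with small polydiscs. By \cite[Proposition 6.4]{ECD}, our space is therefore, over a small polydisc, the product of that polydisc with its fiber at $0$. Take an affinoid open $T$ in this fiber and rescale the polydisc.
\end{proof}

For a $\Q$-divisor $D$ supported on the boundary of a smooth compactification, let $w_D$ be a Weil function. It differs locally by a bounded amount from the valuation of a local equation of $D$. We view $w_D$ on $Y^\circ$ through the first projection.

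\begin{Prop}\label{Prop:Riemann}
Let $Y'\subset Y$ be a quasi-compact open subspace, let $y\in Y'$, and let $f,f_1,\dots,f_s$ be functions of finite level on $Y'^\circ$.
\begin{enumerate}[(i)]
\item If $f$ is bounded, it extends to $Y'$. Every map of finite level from $Y'^\circ$ to an affinoid rigid space over $\cp$ extends to $Y'$.
\item If $f$ is a unit, then $f$ or $f^{-1}$ is bounded near $y$.
\item Suppose that there are a finite set $\mathfrak{D}$ of boundary $\Q$-divisors and a constant $\kappa$ such that, at every geometric point of $Y'^\circ$,
\[
\bigl|\min_i\val(f_i)-w_D\bigr|\le\kappa\quad\text{for some }D\in\mathfrak{D}.
\]
Then, for some $j$, all the ratios $f_i/f_j$ are defined and bounded near $y$.
\end{enumerate}
\end{Prop}

\begin{proof}
Choose $K$ so small, and $\Sigma$ so fine, that $Y'$ and the functions come from $Y_\Sigma$ and are invariant under $K_p\times K_p$. By \ref{sss:density} and openness, we may work on the chart $T\times\mathbb{D}^r$ of Lemma \ref{Lem:Charts}. On its interior we can write
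\[
f=\sum_{\alpha\in\Z[1/p]^r}a_\alpha z^\alpha,\qquad a_\alpha\in\cO(T^\sharp).
\]

(i) At a geometric point of $T$, the norm of $f$ on the torus of polyradius $\rho$ is $\max|a_\alpha|\rho^\alpha$. If $f$ is bounded, then $a_\alpha=0$ unless $\alpha\ge0$, so $f$ extends. The same expansion shows that sections of $\cO^+$ extend to sections of $\cO^+$. For the second claim, embed the affinoid in a polydisc and use density.

(ii) At a geometric point of $T$ and a polyradius $\rho$, the unit $f$ has only one monomial of maximal norm. Otherwise, the lexicographically extreme such monomials of $f$ and $f^{-1}$ would give two in the product $1$. The exponent $\alpha$ of this monomial is locally constant in the point and in $\rho$. The polyradii form a connected set, so $\alpha$ is constant after shrinking $T$. Then $\val(f)-\sum\alpha_i\val(q_i)$ is bounded. On a suitable refinement of $\Sigma$, the divisor of $\prod q_i^{\alpha_i}$ is locally effective or anti-effective. Since $Y$ is the limit over all refinements, (ii) follows.

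(iii) Refine $\Sigma$ beforehand, so that the divisors in $\mathfrak{D}$ are totally ordered near every point. On the chart they give a finite set of exponents $\alpha\in\Q^r$, totally ordered coordinatewise. At each interior point, $\min_i\val(f_i)$ is within a fixed distance of $\val(z^\alpha)$ for one of these $\alpha$. On a small enough polydisc, the values $\val(z^\alpha)$ for distinct $\alpha$ differ by more than twice this distance. The exponent is then unique and locally constant. The interior has connected fibers over $T$, so the exponent is constant after shrinking $T$.

Replacing the $f_i$ by a common power, we may assume that $\alpha\in\Z^r$. The functions $g_i=f_i/z^\alpha$ are bounded, so they extend. Since $\max|g_i|$ is bounded below on the dense interior, some $g_j$ is invertible near a chosen point above $y$. There $f_i/f_j=g_i/g_j$ is bounded.
\end{proof}

\subsection{The Siegel case}

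\begin{Prop}\label{Prop:Siegel}
For $\sP=\GSp(L_\Q)$ with $g\ge2$, the map $Y^\circ\to\cA_{n,\cp}$ induced by $\Theta$ extends to a map $Y\to\overline\cA_{n,\cp}$.
\end{Prop}

\begin{proof}
By \cite[Theorem V.5.8]{FC}, the scheme $\overline\cA_n$ is the normalized blow-up of the minimal compactification along an ideal $J$. The pullback of $J$ cuts out a boundary divisor, with multiplicities $d_i$ say. By \cite[Theorem 3.3.18]{Sch15}, $\Gr$ is covered by affinoids whose preimages under $\pi_\HT$ come from affinoids in the minimal compactification at some finite level $K$. Since $\pi_\HT\circ\Theta=\mathrm{pr}_2$, each $y\in Y$ has a quasi-compact open neighborhood $Y'$ such that $\Theta_K$ maps $Y'^\circ$ into such an affinoid $\Spa R$.

Let $f_1,\dots,f_s$ be the pullbacks under $\Theta_K$ of generators of $JR$. At a point $(x,m)$ with $x'=\Theta(x,m)$, the number $\min_i\val(f_i)$ differs by a bounded amount from $\sum d_it_i(x')$. By Theorem \ref{Thm:Raynaud} and \eqref{eq:matrices}, this sum is one of finitely many rational linear combinations of the $t_i(x)$. The $t_i(x)$ are Weil functions of boundary divisors, so Proposition \ref{Prop:Riemann}(iii) applies.

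After shrinking $Y'$, its interior thus maps into an affinoid in the normalized blow-up of $\Spa R$ along $JR$. The map extends by Proposition \ref{Prop:Riemann}(i), and this blow-up maps to $\overline\cA_{n,\cp}$. The local extensions glue by uniqueness.
\end{proof}

\subsection{Ascending and descending the extension}

\subsubsection{}
We call a morphism $f\colon\sP\to\sP'$ \emph{toric} if its kernel is central, or if it is the quotient by $\sU$. In the second case we use levels $K=K_\sW\rtimes K_\sG$ and $K'=f(K)$. Then $\Sh_K(\sP)\to\Sh_{K'}(\sP')$ is, over $\cp$, a torsor under a split torus.

\begin{Lem}\label{Lem:Units}
Let $S\to S'$ be a map of smooth toroidal compactifications induced by a toric morphism $f$. Then $S'$ is covered by Zariski open subsets $\Omega$ with the following property. There are units $u_1,\dots,u_s$ on the interior of $S_\Omega$ such that the closure of their graph in $S_\Omega\times(\mathbb{P}^1)^s$ is finite over $\Omega\times(\mathbb{P}^1)^s$.
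\end{Lem}

\begin{proof}
Choose $\Omega$ so that the boundary components are principal and, in the second case, the torsor is trivial over the interior. Let $\mathfrak{U}$ be the group of units generated by the boundary equations of $\Omega$ and, in the second case, the characters of the torus. For each stratum $S_\sigma$ of $S$, let $\mathfrak{U}_\sigma\subset\mathfrak{U}$ consist of the elements that are invertible along $S_\sigma$. Let the $u_i$ include generators of all the $\mathfrak{U}_\sigma$. The closure of the graph is proper over $\Omega\times(\mathbb{P}^1)^s$. So it suffices to show that $\mathfrak{U}_\sigma$ defines a quasi-finite map on each fiber of $S_\sigma$ over $\Omega$.

We read this off from the boundary charts \cite[Chapters 6 and 7]{Pink}. The cone $\sigma$ lies in $\sU_1(\R)$ for a rational boundary component $\sP_1$ of $\sP$. It maps into the interior of a cone $\sigma'\subset\sU_1'(\R)$ for a boundary component $\sP_1'$ of $\sP'$. The morphism $\sP_1/\sU_1\to\sP_1'/\sU_1'$ has central kernel, so it is finite on Shimura varieties. Up to finite maps, the fibers of $S_\sigma\to S'$ are therefore torsors under the torus with cocharacter space $f^{-1}\langle\sigma'\rangle/\langle\sigma\rangle$, where $\langle-\rangle$ is the linear span.

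In the chart, the elements of $\mathfrak{U}$ are characters of the torus attached to $\sU_1$, up to local units on $S'$. The kernel of $\sU_1\to\sU_1'$ is $0$ or $\sU$, according to the case. Hence these characters span the dual of $f^{-1}\langle\sigma'\rangle$. Those in $\mathfrak{U}_\sigma$ then span the dual of $f^{-1}\langle\sigma'\rangle/\langle\sigma\rangle$, as required.
\end{proof}

\begin{Prop}\label{Prop:Ascend}
Let $\sP\to\sP'$ be toric. If the uniformization of $\sP'$ extends to a map into one smooth toroidal compactification $S'$, then $\sP$ is extendable.
\end{Prop}

\begin{proof}
Treat first the case of central kernel. Applied to the identity of $\sP'$, it shows that $S'$ may be chosen freely in the second case. In both cases it then suffices to extend $\Theta_K$ to a compactification $S\to S'$ as in Lemma \ref{Lem:Units}.

By functoriality, $Y^\circ\to S'$ extends to $Y$. Near a point $y$ it lands in an affinoid contained in one of the $\Omega$. By Proposition \ref{Prop:Riemann}(ii), each $u_i\circ\Theta_K$ or its inverse is bounded near $y$. So the interior of a neighborhood of $y$ maps into an affinoid of $\Omega\times(\mathbb{P}^1)^s$. The preimage of this affinoid in the closure of the graph is again affinoid. Extend by Proposition \ref{Prop:Riemann}(i) and project to $S$.
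\end{proof}

\begin{Prop}\label{Prop:PureExtend}
Every pure datum $\sG$ of abelian type is extendable.
\end{Prop}

\begin{proof}
By \cite[Lemma 4.4.3 and the proof of Theorem 4.4.1]{DHKZ2}, there is an ad-isomorphism $\sG_3\to\sG$ preserving the local reflex field, such that $\sG_3$ maps with central kernel to a Siegel datum. By Propositions \ref{Prop:Siegel} and \ref{Prop:Ascend}, $\sG_3$ is extendable.

Let $S_3^+\to S^+$ be the induced map on connected components of $\Sh^\tor(-)_{\cp}$. Both sides are limits of toroidal compactifications of quotients of the same domain, by two families of commensurable arithmetic groups \cite[Section 2.1]{Del}. So this map is the sheaf quotient by a profinite group, namely the kernel of the map between the two completions of one such arithmetic group. Let $\pi_0$ be the profinite set of components of $\Sh^\tor(\sG)_{\cp}$. A continuous section of the orbit map $\sG(\af)\to\pi_0$ identifies $\Sh^\tor(\sG)_{\cp}$ with $\pi_0\times S^+$. Together with Theorem \ref{Thm:Pure}(iii), this gives a universally open v-cover
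\[
\pi_0\times G(\qp)\times\bigl(S_3^+\times_{\Bun_{G_3}}\Gr\bigr)\longrightarrow Y .
\]
On its interior, $\Theta_\sG$ is given by Hecke translates of $\Theta_{\sG_3}$, by functoriality. It therefore extends over this cover, and we conclude by \ref{sss:density}.
\end{proof}

\subsection{The mixed case}

\begin{Prop}\label{Prop:KugaExtend}
The datum $\sH_g/\sU$ is extendable.
\end{Prop}

\begin{proof}
We use the notation of Section \ref{sub:motives}. In a smooth toroidal compactification for $\sG'$ of principal level $n\ge3$, consider the boundary divisor indexed by $\lambda_0$. It is a smooth toroidal compactification $S$ of the mixed Shimura variety of level $n$ for $\sH_g/\sU$, see \cite[Chapter 7]{Pink}. In the limit we obtain a map $i\colon\Sh^\tor(\sH_g/\sU)\to\Sh^\tor(\sG')$.

Let $x$ be a geometric point of $\cN$, with image $\bar x$ in $\Sh(\sH_g/\sU)$. The map $t\mapsto j(tx)$ on the punctured disc $\{\val(t)\ge0\}\subset\tGm$ extends to $t=0$, with value $i(\bar x)$. Indeed, at level $n$ the completion of the family $\cG/(tu)^\Z$ at $t^{1/n}=0$ is Mumford's construction, which defines the chart along $S$; see \cite[Chapter III and Theorem IV.6.7]{FC}. In particular, $i$ is compatible with $\pi_\HT$.

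By Proposition \ref{Prop:PureExtend}, $\Theta_{\sG'}$ has an extension $\Theta^\tor_{\sG'}$ over the boundary. By \eqref{eq:Heisenberg} we have $\Theta_{\sG'}(j(tx),m)=j(t^{c(x,m)}\Theta(x,m))$. Evaluating at $t=0$ gives
\[
\Theta^\tor_{\sG'}(i(\bar x),m)=i(\Theta(\bar x,m)).
\]
Thus $\Theta^\tor_{\sG'}\circ(i\times\mathrm{id})$ extends $i\circ\Theta$ to $\Sh^\tor(\sH_g/\sU)\times_{\Bun_{H_g}}\Gr$. By density, at level $n$ it lands in the closed subvariety $S$. By Lemma \ref{Lem:Local}, its source is a universally open v-cover of the space $Y$ for $\sH_g/\sU$. We obtain $Y\to S$ from \ref{sss:density}, and conclude by Proposition \ref{Prop:Ascend} for the identity morphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Theorems \ref{Thm:Pure}(i) and \ref{Thm:Reduction} give $\Theta$, the stack $\Igs_{K^p}(\sP)$, and the smoothness statement. By Propositions \ref{Prop:PureExtend} and \ref{Prop:KugaExtend}, the uniformization of the target of \eqref{eq:Kuga} extends to a product of smooth toroidal compactifications. Apply Proposition \ref{Prop:Ascend} first to \eqref{eq:Kuga} and then to $\sP\to\sP/\sU$. This shows that $\sP$ is extendable.

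Passing to the limit and descending from $\cp$ to $E$, we obtain $\Theta^\tor\colon Y\to\Sh^\tor(\sP)$. It is a global uniformization by density. As in Section \ref{sub:finite}, it defines $\Igs^\tor_{K^p}(\sP)$ and the Cartesian squares. Openness, density and properness may be checked after pulling back along the v-cover $\BL$, where they are clear. Finally, by Lemma \ref{Lem:Stiff} and Proposition \ref{Prop:Rigidity}, global uniformizations of $\Sh(\sP)$ are unique and functorial. By density, the same holds for $\Sh^\tor(\sP)$.
\end{proof}

\begin{thebibliography}{DvHKZ26}

\bibitem[BGH+]{BGH} C. Blakestad, D. Gvirtz-Chen, B. Heuer, D. Shchedrina, K. Shimizu, P. Wear and Z. Yao, \emph{Perfectoid covers of abelian varieties}, arXiv:1804.04455.

\bibitem[BL91]{BL} S. Bosch and W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991).

\bibitem[BP21]{BP} G. Boxer and V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

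\bibitem[Bry83]{Bry} J.-L. Brylinski, \emph{``1-motifs'' et formes automorphes}, Journ\'ees automorphes, Publ. Math. Univ. Paris VII 15, 1983.

\bibitem[CHZ26]{CHZ} A. Caraiani, L. Hamann and M. Zhang, \emph{Intersection cohomology of Igusa stacks}, arXiv:2607.25889.

\bibitem[CS24]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).

\bibitem[Con06]{Con} B. Conrad, \emph{Relative ampleness in rigid geometry}, Ann. Inst. Fourier 56 (2006).

\bibitem[DvHKZ24]{DHKZ1} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[DvHKZ26]{DHKZ2} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

\bibitem[Del79]{Del} P. Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2, 1979.

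\bibitem[FC90]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GL]{GL} I. Gleason and J. Louren\c{c}o, \emph{On the connectedness of $p$-adic period domains}, arXiv:2210.08625.

\bibitem[HJ]{HJ} D. Hansen and C. Johansson, \emph{Perfectoid Shimura varieties and the Calegari--Emerton conjectures}, arXiv:2011.03951.

\bibitem[Heu21]{Heu} B. Heuer, \emph{Pro-\'etale uniformisation of abelian varieties}, preprint, 2021.

\bibitem[Ked16]{Ked} K. Kedlaya, \emph{Noetherian properties of Fargues--Fontaine curves}, Int. Math. Res. Not. (2016).

\bibitem[Kim25]{Kim} D. Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.

\bibitem[MW26]{MW} S. Mao and P. Wu, \emph{Canonical extensions of $p$-adic shtukas on toroidal compactifications of Shimura varieties}, arXiv:2605.30086.

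\bibitem[Pin90]{Pink} R. Pink, \emph{Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften 209, 1990.

\bibitem[Schn26]{Schn} F. Schnelle, \emph{Igusa stacks for certain abelian-type Shimura varieties}, arXiv:2601.07383.

\bibitem[Sch12]{Sch12} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Sch17]{ECD} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[She]{Shen} X. Shen, \emph{Perfectoid Shimura varieties of abelian type}, arXiv:1507.01824.

\bibitem[Zha23]{Zha} M. Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.

\end{thebibliography}

\end{document}
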